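\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathtt{opt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Improved Approximation and Hardness for\\ Coloring Circular-Arc Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Circular-Arc Coloring (CAC), the input is a family of arcs of a circle, and the goal is to color them with as few colors as possible so that overlapping arcs get different colors. To our knowledge, the best approximation ratio for all instances is $3/2$ (Karapetian, 1980). Kumar (1998) obtained $1+1/e+o(1)\approx 1.368$ when the optimum is superlogarithmic. For Ring Routing and Coloring (RRC), where each request may use either side of the circle, the corresponding ratios are $2$ and about $1.684$. Both problems are NP-hard, but an approximation scheme had been neither found nor ruled out.

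We give a randomized polynomial-time $(4/3+\eps)$-approximation algorithm for all instances of both problems. We also prove that both are APX-hard, so neither has a polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$. The algorithm adapts \emph{container packing} from three-dimensional Knapsack. Apart from color classes of at most three arcs, all arcs are assigned to a constant number of containers, inside which only the load matters. The hardness proof shows that the classes of three arcs are a real obstacle. It rests on a version of the PCP theorem whose queries follow a constant number of increasing maps.
\end{abstract}

\section{Introduction}
Circular-Arc Coloring (CAC) is a classical problem in algorithmic graph theory. We are given arcs of a circle and must partition them into the minimum number of classes of pairwise disjoint arcs. It models register allocation in loops, periodic scheduling, and wavelength assignment in optical rings. In the last application the routes are often not prescribed: a request names two nodes and may be sent either way around the ring. We call this variant Ring Routing and Coloring (RRC).

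If some point of the circle is uncovered, the arcs are intervals, and the number of colors needed equals the maximum load. In 1975, Tucker \cite{Tucker} showed that twice the load always suffices, and conjectured that $3/2$ times the clique number does too. Karapetian \cite{Karapetian} proved this in 1980, which yields a $3/2$-approximation. In the same year, Garey, Johnson, Miller, and Papadimitriou \cite{GJMP} showed that CAC is NP-hard, though solvable in polynomial time for any fixed number of colors. Kumar \cite{Kumar} rounded a multicommodity flow relaxation to obtain a randomized $(1+1/e+o(1))$-approximation when the optimum is $\omega(\log n)$.

For RRC, Raghavan and Upfal \cite{RU} gave a $2$-approximation, and Erlebach and Jansen \cite{EJ} proved NP-hardness. Kumar \cite{Kumar} obtained the ratio $3/2+1/(2e)+o(1)$, again for a superlogarithmic optimum.

The NP-hardness proofs only separate $k$ colors from $k+1$. They leave open whether either problem has a polynomial-time approximation scheme (PTAS). The difficulty is that two arcs are compatible when their endpoints satisfy an \emph{inequality}. A few spare colors then allow many arcs to shift to neighboring partners, which destroys the usual gadgets.

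\subsection{Our results}
We improve all the ratios above and settle the question of a PTAS (see Table~\ref{tab:summary}).

The algorithm (Theorem~\ref{thm:main}) follows the \emph{container packing} method of Jansen, Kar, Khan, Sreenivas, and Tutas \cite{JKKST} for 3D Knapsack, which builds on \cite{Galvez}. That method restructures an optimal solution into $O(1)$ containers, each with a capacity constraint and a simple packing algorithm. It then guesses the containers and solves an assignment problem. Our container is a group of colors that all leave the same point of the circle unused. Its capacity constraint bounds the load, and its algorithm is interval coloring.

We show that $O(1/\eps)$ containers can absorb every color class with four or more significant arcs, at a cost of $4/3$ colors per class. Classes of two or three arcs are more expensive to absorb. We therefore keep two thirds of the former and one third of the latter intact, using a two-stage rounding procedure.

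We then show that, for some constant $\eps_0>0$, it is NP-hard to approximate either problem within $1+\eps_0$ (Theorem~\ref{thm:hard}). Inequalities that close up around the circle must be equalities, provided that the gadgets are linked by order-preserving maps. So we prove that gap satisfiability remains NP-hard when the occurrences of variables follow $O(1)$ increasing maps (Lemma~\ref{lem:monotone}). The constant $\eps_0$ is very small, and the exact threshold between $1+\eps_0$ and $4/3$ remains open.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & \textbf{Previous} & \textbf{Previous, large optimum} & \textbf{Our ratio} & \textbf{Our hardness}\\
\hline
CAC & $3/2$ \cite{Karapetian} & $1.368$ \cite{Kumar} & $4/3+\eps$ & $1+\eps_0$\\
\hline
RRC & $2$ \cite{RU} & $1.684$ \cite{Kumar} & $4/3+\eps$ & $1+\eps_0$\\
\hline
\end{tabular}
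\caption{Our results and the best earlier ratios known to us.}
\label{tab:summary}
\end{table}

\subsection{Related work}
CAC is solvable in polynomial time when no arc contains another \cite{OBB}. Better ratios are also known when many arcs are needed to cover the circle \cite{VP,CK}; we make no such assumption. Marx \cite{Marx} gave a short NP-hardness proof through disjoint paths, in which the edges of a digraph become arcs. We use the same correspondence. PCPs on other prescribed graphs, such as de Bruijn graphs, appear in \cite{DM}. Other tools are credited where they are used.

\section{Notation and Preliminaries}
We treat both problems together. A \emph{ring} is a cycle, and its edges are called \emph{links}. An \emph{arc} is a nonempty set of consecutive links. We are given a ring and a set $I$ of $n$ \emph{requests}. A \emph{fixed} request has one arc, and a \emph{free} request has two complementary arcs. A \emph{coloring} picks one arc and one color for each request, so that arcs of the same color are disjoint. Let $\opt$ be the minimum number of colors. In CAC all requests are fixed, and in RRC all are free.

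The \emph{load} of a family of arcs on a link is the number of arcs containing that link. We write $a_+=\max\{a,0\}$. Throughout, $\eps\in(0,1/2]$ is a constant, and $O_\eps(\cdot)$ hides factors depending on $\eps$.

\subsection{Subroutines}
\begin{lemma}[Folklore]\label{lem:interval}
Let $A_1,\dots,A_s$ be arcs that avoid a common link. In polynomial time we can
\begin{enumerate}
\item color them with as many colors as their maximum load, and
\item find signs $\sigma_i\in\{-1,1\}$ with $|\sum_{i:\ell\in A_i}\sigma_i|\le 1$ for every link $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
The arcs are intervals, so greedy coloring gives the first part. For the second, let $d_\ell$ be the load on $\ell$. The system $u\in[0,1]^s$, $\lfloor d_\ell/2\rfloor\le\sum_{i:\ell\in A_i}u_i\le\lceil d_\ell/2\rceil$ is feasible and totally unimodular. Take an integral solution and set $\sigma_i=2u_i-1$.
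\end{proof}

\begin{lemma}[\cite{GJMP}]\label{lem:small}
For every constant $K$, there is a polynomial-time algorithm that finds an optimal coloring whenever $\opt\le K$.
\end{lemma}
The result of \cite{GJMP} is for fixed requests. For free requests, first guess the at most $K$ requests that use a given link. This determines all the arcs.

The \emph{matching polytope} of a graph consists of the nonnegative edge weightings with weight at most $1$ at each vertex and at most $(|S|-1)/2$ inside each vertex set $S$ of odd size. It has a polynomial-time separation oracle.

\begin{lemma}[\cite{CVZ}]\label{lem:cvz}
Given a point $x$ of the matching polytope, one can sample in polynomial time a matching $R$ with $\Pr[e\in R]=(1-\eps)x_e$ for every edge $e$. Moreover, for any coefficients $c_e\in[0,1]$, with $\mu=\E[c(R)]$, and any $\delta\in[0,1]$,
\[\Pr[c(R)\le(1-\delta)\mu]\le\exp(-\Omega(\eps\delta^2\mu)).\]
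\end{lemma}
Integrating this tail bound gives $\E[(\mu-c(R))_+]=O(\sqrt{\mu/\eps})$.

\section{Container Packing}
In this section we define containers and show how to turn a fractional container packing into a coloring. We then state the structural lemma, which guarantees that a cheap container packing exists.

\subsection{Containers and bundles}
Each link $p$ defines a \emph{container} $C_p$. It \emph{admits} a request $i$ if $i$ has an arc avoiding $p$. That arc is unique, and we denote it by $A_{ip}$. By Lemma~\ref{lem:interval}, the requests assigned to $C_p$ can be colored with as many colors as the maximum load of their arcs $A_{ip}$.

For a nonempty set $P$ of links, let $H_P$ be the set of requests that no $C_p$ with $p\in P$ admits. These are the fixed requests whose arcs contain $P$, and each will get its own color. A \emph{bundle} is a set $e$ of two or three requests from $I\setminus H_P$ that can share a color. We call it a \emph{pair} or a \emph{triple}, and set $\alpha_e=2/3$ or $\alpha_e=1/3$, respectively.

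\begin{definition}[Container packing]
A \emph{container packing} consists of a nonempty set $P$ of links and three kinds of nonnegative numbers: a weight $x_e$ for each bundle, a capacity $y_p$ for each $p\in P$, and a fraction $z_{ip}$ for each $p\in P$ and each request $i$ admitted by $C_p$. The weights of the pairs must lie in the matching polytope, and
\begin{align}
\sum_{e\ni i}x_e&\le 1 &&\text{for all } i\in I\setminus H_P,\label{eq:degree}\\
\sum_{e\ni i}\alpha_ex_e+\sum_p z_{ip}&=1 &&\text{for all } i\in I\setminus H_P,\label{eq:cover}\\
\sum_{i:\ell\in A_{ip}}z_{ip}&\le y_p &&\text{for all $p\in P$ and all links }\ell.\label{eq:capacity}
\end{align}
Its \emph{cost} is $|H_P|+\sum_e\alpha_ex_e+\sum_py_p$. It is \emph{guessable} if $|P|\le 4/\eps+1$.
\end{definition}

Informally, a bundle $e$ is to become a color class with probability $\alpha_ex_e$, and the remaining requests go into containers. A cheapest guessable container packing can be found in polynomial time, by solving one linear program for each of the polynomially many sets $P$.

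\subsection{From a container packing to a coloring}
\begin{theorem}\label{thm:round}
Given a guessable container packing of cost at most $\Lambda$, where $\Lambda\ge1$, a randomized polynomial-time algorithm finds a coloring with at most $(1+2\eps)\Lambda+O_\eps(\Lambda^{3/4})$ colors in expectation.
\end{theorem}

We need two lemmas. The first selects the bundles. Note that $\sum_ex_e\le3\Lambda$.

\begin{lemma}\label{lem:bundles}
We can sample a family $M$ of disjoint bundles that contains each triple $e$ with probability $\alpha_ex_e$ and each pair $e$ with probability $(1-\eps)\alpha_ex_e$. Moreover, let $X_i$ indicate that $M$ covers request $i$. For any coefficients $b_i\in[0,1]$, the sum $Y=\sum_ib_iX_i$ satisfies $\E[(\E Y-Y)_+]=O_\eps(\sqrt\Lambda)$.
\end{lemma}
\begin{proof}
\textbf{Triples.} We use exponential clocks, as in \cite{AAZ}. Let $\tau_i$ be the total weight of the triples containing $i$. Give each triple $e$ an independent clock of rate $x_e$, and each singleton $\{i\}$ a clock of rate $1-\tau_i$. The rates at each request sum to $1$. A set is \emph{first at $i$} if its clock rings earliest among the sets containing $i$.

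Let $R_e\le3$ be the total rate of the sets meeting $e$. A triple $e$ is first at all three of its requests with probability $x_e/R_e$. In that case, we select it if an independent coin of bias $R_e/3$ shows heads. The selected triples form a disjoint family $M_3$, and $\Pr[e\in M_3]=x_e/3$.

\textbf{Pairs.} For a pair $uv$, let $q_{uv}$ be the probability that $M_3$ covers neither $u$ nor $v$. Then $q_{uv}\ge1-(\tau_u+\tau_v)/3$. We can compute $q_{uv}$ by inclusion--exclusion. Indeed, by memorylessness, two disjoint triples $e,f$ are both selected with probability $x_ex_f(R_e+R_f)/(9R_{ef})$, where $R_{ef}$ is the total rate of the sets meeting $e\cup f$. Define
\[\bar x_{uv}:=\frac{2x_{uv}}{3q_{uv}}\le\frac{2x_{uv}}{3-\tau_u-\tau_v}.\]

\begin{claim}
The vector $\bar x$ lies in the matching polytope.
\end{claim}
\begin{proof}
By \eqref{eq:degree}, the $\bar x$-weight at $u$ is at most $2(1-\tau_u)/(2-\tau_u)\le1$.

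Now let $S$ have odd size at least $3$. All sums below range over requests or pairs inside $S$. Put $\delta_u=1-\sum_vx_{uv}$, so that $\tau_u\le\delta_u\le1$. Also put $\Delta=\sum_u\delta_u=|S|-2\sum_{uv}x_{uv}$. The odd-set constraint for $x$ gives $\Delta\ge1$. Since $2/(3-s)\le1+(s-1)_+$ for $s\in[0,2]$,
\[2\sum_{uv}\bar x_{uv}\le|S|-\Delta+\sum_u\sum_vx_{uv}(\delta_u+\delta_v-1)_+.\]
It suffices to bound the double sum by $\Delta-1$. Let $s$ be the sum of the two largest values $\delta_u$. If $s\le1$, the double sum is zero. Otherwise, the two corresponding requests $u$ together contribute at most $(2-s)(s-1)\le s-1$, and every other $u$ contributes at most $\delta_u$. The total is at most $\Delta-1$.
\end{proof}

After sampling $M_3$, set $\bar x$ to zero on all pairs that meet a selected triple. Apply Lemma~\ref{lem:cvz} to the result, and let $M$ be the union of $M_3$ and the sampled matching. A pair $uv$ is selected with probability $(1-\eps)q_{uv}\bar x_{uv}=(1-\eps)\frac23x_{uv}$, as required.

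\textbf{Concentration.} Let $Y'=\E[Y\mid M_3]$. If $U$ is the set of requests covered by $M_3$, then
\[Y'=\sum_{i\in U}b_i+(1-\eps)\sum_{uv:\ u,v\notin U}\bar x_{uv}(b_u+b_v).\]
This expression changes by at most $3$ when one request enters or leaves $U$.

Suppose we resample the clock and coin of a triple $e$. This has no effect unless $e$ is first at some request before or after the change, which has probability at most $6x_e$. Similarly, resampling the clock of $\{i\}$ has no effect unless some triple is first at $i$ before or after, which has probability at most $2\tau_i$. In either case, at most six triples enter or leave $M_3$. The Efron--Stein inequality therefore gives $\operatorname{Var}(Y')=O(\sum_ex_e+\sum_i\tau_i)=O(\Lambda)$.

Given $M_3$, we apply Lemma~\ref{lem:cvz} with $c_{uv}=(b_u+b_v)/2$ and $\mu\le\sum\bar x_{uv}\le6\Lambda$. This yields $\E[(Y'-Y)_+]=O_\eps(\sqrt\Lambda)$. The lemma follows from $(\E Y-Y)_+\le|\E Y'-Y'|+(Y'-Y)_+$.
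\end{proof}

The second lemma makes the assignment to containers integral. It rounds one binary digit at a time, as in \cite{LSV}.

\begin{lemma}\label{lem:assign}
Suppose each request $i$ in a set $J$ is distributed in fractions $b_{ip}$, with $\sum_pb_{ip}=1$, over the containers $C_p$, $p\in P$, that admit it. In polynomial time, we can assign each request of $J$ to one such container so that no load grows by more than $3|P|$.
\end{lemma}
\begin{proof}
Let $s=\lceil\log_2n\rceil$. Round each $b_{ip}$ up or down to a multiple of $2^{-s}$, keeping the sum for each request. Every load changes by at most $1$.

Now suppose all fractions are multiples of $2^{-s}$, where $s\ge1$. Each request has an even number of fractions that are odd multiples, and we pair these up arbitrarily. Fix two links $p,p'\in P$, and consider the requests $i$ for which $b_{ip}$ is paired with $b_{ip'}$. Divide them into two groups, according to whether $A_{ip}$ and $A_{ip'}$ are equal or complementary. In each group, apply Lemma~\ref{lem:interval} to the arcs $A_{ip}$ to obtain signs $\sigma_i$. Add $\sigma_i2^{-s}$ to $b_{ip}$ and subtract it from $b_{ip'}$.

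The first group changes each load by at most $2^{-s}$. In the second group, all arcs $A_{ip}$ contain $p'$, so $|\sum_i\sigma_i|\le1$. Hence the signed load of their complements is at most $2$ in absolute value on every link. This group thus changes each load by at most $2\cdot2^{-s}$.

After treating all $p,p'$, the fractions are nonnegative multiples of $2^{-(s-1)}$, and zero fractions have stayed zero. Each load has changed by at most $3(|P|-1)2^{-s}$. We repeat until $s=0$. The total change is at most $1+3(|P|-1)\le3|P|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Sample $M$ by Lemma~\ref{lem:bundles}. Give one color to each bundle of $M$ and to each request of $H_P$. This takes at most $|H_P|+\sum_e\alpha_ex_e$ colors in expectation.

Let $a_i=\sum_{e\ni i}\alpha_ex_e$. Then $a_i\le2/3$, $\sum_ia_i\le3\Lambda$, and $(1-\eps)a_i\le\E X_i\le a_i$. We distribute each remaining request in the fractions $b_{ip}=z_{ip}/(1-a_i)$, which sum to $1$ by \eqref{eq:cover}. The load of $C_p$ on a link $\ell$ becomes
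\[Z_p(\ell)=\sum_{i:\ell\in A_{ip}}b_{ip}(1-X_i).\]
As $1-\E X_i\le1-a_i+\eps a_i\le(1+2\eps)(1-a_i)$, constraint \eqref{eq:capacity} gives $\E Z_p(\ell)\le(1+2\eps)y_p$.

We next bound all links at once. Fix $p$, and put weight $a_i$ on both end nodes of each arc $A_{ip}$. The total weight is at most $6\Lambda$. So we can greedily cut the ring at nodes into $O(\Lambda^{1/4})$ windows, each with weight at most $\Lambda^{3/4}$ on its interior nodes. For a window $W$, let $Y_W=\sum_{i:W\subseteq A_{ip}}b_{ip}X_i$. An arc that meets $W$ without containing it ends at an interior node of $W$. Hence, for every $\ell\in W$,
\[Z_p(\ell)-\E Z_p(\ell)=\sum_{i:\ell\in A_{ip}}b_{ip}(\E X_i-X_i)\le(\E Y_W-Y_W)_++\Lambda^{3/4}.\]
Summing the bound of Lemma~\ref{lem:bundles} over the windows, we obtain
\[\E\max_\ell Z_p(\ell)\le(1+2\eps)y_p+O_\eps(\Lambda^{3/4}).\]
Finally, we apply Lemma~\ref{lem:assign} and color each container by Lemma~\ref{lem:interval}. Since $|P|=O_\eps(1)$, the theorem follows.
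\end{proof}

\subsection{Our Structural Lemma}
\begin{lemma}\label{lem:structure}
There is a guessable container packing of cost at most $(4/3+\eps)\opt$.
\end{lemma}

We prove this in Section~\ref{sec:structure}. It implies our algorithmic result.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a randomized polynomial-time algorithm for CAC and RRC that always returns a valid coloring and uses at most $(4/3+\eps)\opt$ colors in expectation.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:round} to a cheapest guessable container packing. By Lemma~\ref{lem:structure}, the expected number of colors is at most $(4/3+O(\eps))\opt+O_\eps(\opt^{3/4})$. The last term is at most $\eps\,\opt$ once $\opt$ exceeds some constant $K(\eps)$. For $\opt\le K(\eps)$, Lemma~\ref{lem:small} finds an optimal coloring. We run both algorithms, return the better result, and rescale $\eps$.
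\end{proof}

\section{Proof of Structural Lemma}\label{sec:structure}
\paragraph{Choice of containers.}
Fix an optimal coloring and identify each request with its chosen arc. Fix any link $o$. For a color class $c$, let $n_c(P)$ be the number of its arcs that meet $P$. Among all sets $P$ containing $o$, choose one that maximizes
\[\sum_c\min\{4,n_c(P)\}-\eps\,\opt\,|P|.\]
Comparing with $\{o\}$ shows that $|P|\le4/\eps+1$. From now on, we write $n_c=n_c(P)$.

\paragraph{Classification of arcs.}
Call an arc \emph{minor} if it misses $P$ and its class has $n_c\le3$. Adding a link $\ell\notin P$ to $P$ would raise the sum above by the number of minor arcs containing $\ell$. By the choice of $P$, the minor arcs therefore have load at most $\eps\,\opt$. We assign them all to $C_o$, at cost at most $\eps\,\opt$, and remove them from their classes. A class with $n_c\le3$ now has exactly $n_c$ arcs.

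\paragraph{Repacking the classes.}
We treat the classes one at a time, and raise each capacity by the largest load that the class puts on that container. It remains to show that each class costs at most $4/3$.

\textbf{Case 1: no arc of $c$ contains $o$.} We assign all of $c$ to $C_o$, at cost at most $1$.

\textbf{Case 2: $c$ is a single arc containing $o$.} The request either lies in $H_P$ or can be assigned to a container that admits it. The cost is $1$.

\textbf{Case 3: some arc of $c$ contains $o$, and $n_c\ge2$.} Let $s=\min\{4,n_c\}-1$. Choose $s$ arcs of $c$ that meet $P$ and avoid $o$. For each chosen arc $A$, pick a link $p\in A\cap P$. Assign one third of $A$ to $C_o$, and one third of every other arc of $c$ to $C_p$. This is allowed, because the other arcs are disjoint from $A$ and so avoid $p$.

In total, a fraction $s/3$ of each arc of $c$ has been assigned. The containers other than $C_o$ need total capacity $s/3$. The container $C_o$ needs capacity only $1/3$, since the chosen arcs are disjoint.

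If $s=3$, the class is fully assigned. Otherwise $c$ is a bundle with $\alpha_c=1-s/3$, and we set $x_c=1$. In both cases \eqref{eq:cover} holds, and the cost is
\[\Bigl(1-\frac s3\Bigr)+\frac s3+\frac13=\frac43.\]

All other bundles get weight zero. The bundles of weight $1$ are disjoint, so \eqref{eq:degree} and the matching constraints hold. This proves Lemma~\ref{lem:structure}.\qed

\section{Hardness of Approximation}
In this section we prove the following result.

\begin{theorem}\label{thm:hard}
There is a constant $\eps_0>0$ such that, given an instance of CAC and an integer $k$, it is NP-hard to distinguish $\opt\le k$ from $\opt>(1+\eps_0)k$. The same holds for RRC. In particular, neither problem has a PTAS unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}

We reduce from formulas of a special shape. The word ``monotone'' below refers to the order of the variables, and literals may have either sign.

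\begin{definition}
A CNF formula over linearly ordered variables is \emph{$D$-monotone} if each clause is a list of between $1$ and $D$ literals on distinct variables, and the clauses are partitioned into at most $D$ sequences with the following property. Within a sequence, all clauses have the same length, and for each $j$ the variable of the $j$-th literal strictly increases from one clause to the next.
\end{definition}

\begin{lemma}\label{lem:monotone}
There are constants $D$ and $\gamma>0$ for which it is NP-hard to distinguish satisfiable $D$-monotone formulas from those in which every assignment violates at least a $\gamma$-fraction of the clauses. The order and the sequences are part of the input.
\end{lemma}

We prove Lemma~\ref{lem:monotone} in Sections~\ref{sec:shift} and~\ref{sec:formula}, and deduce Theorem~\ref{thm:hard} in Section~\ref{sec:arcs}.

\subsection{Verifiers with shifted queries}\label{sec:shift}
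\begin{definition}
A \emph{shift verifier} consists of the following, all listed explicitly.
\begin{itemize}
\item A set of random strings $\Omega=\Z_{N_1}\times\dots\times\Z_{N_r}$.
\item \emph{Tables.} A table $T$ has an index set $S(T)\subseteq[r]$. It stores one $m$-bit \emph{symbol} at each address in $\prod_{i\in S(T)}\Z_{N_i}$. The contents of the tables form the \emph{proof}, which is not part of the verifier.
\item \emph{Queries.} A query names a table $T$ and arbitrary functions $\sigma_i$, $i\in S(T)$. On the string $x\in\Omega$, it reads the symbol of $T$ at the address $\bigl(x_i+\sigma_i(x_1,\dots,x_{i-1})\bigr)_{i\in S(T)}$.
\item For each $x\in\Omega$, a circuit that accepts or rejects the symbols read.
\end{itemize}
It is \emph{narrow} if each circuit uses only one bit of each symbol read. The position of that bit may depend on $x$.
\end{definition}

By a \emph{good} verifier we mean a polynomial-time map from 3SAT formulas to shift verifiers with three properties. First, $r$ and the numbers of tables and queries are bounded by a constant. Second, for a satisfiable formula, some proof is accepted on all $x$. Third, for an unsatisfiable formula, every proof is rejected on at least a constant fraction of $\Omega$, called the \emph{gap}.

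If every circuit uses $O(1)$ bits, then repeating queries makes the verifier narrow. So the PCP theorem \cite{AS,ALMSS} gives a good narrow verifier with $r=1$ and a single table with empty index set. Its only symbol is the whole PCP proof. We will shrink the symbols to one bit, using the polynomial encoding and composition ideas of \cite{AS,ALMSS}. We need PCPs of proximity in the following form.

\begin{theorem}[\cite{BGHSV,DR}]\label{thm:pcpp}
For every constant $\rho>0$, there is a polynomial-time algorithm that maps a Boolean circuit $C$ to a nonadaptive test with the following properties. The test uses $O(\log|C|)$ random bits and reads $O(1)$ bits from an input $u$ of $C$ and from an auxiliary string of length $|C|^{O(1)}$. If $C$ accepts $u$, some auxiliary string makes the test always accept. If $u$ has relative distance at least $\rho$ from every input accepted by $C$, the test rejects with probability at least $1/2$ for every auxiliary string.
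\end{theorem}

\begin{lemma}\label{lem:shrink}
If there is a good narrow verifier with symbols of polynomially bounded length $m\ge4$, then there is one with symbols of length $(\log m)^{O(1)}$.
\end{lemma}
\begin{proof}
\textbf{Encoding a symbol.} Let $h=\lceil\log_2m\rceil$, $\nu=\lceil\log_hm\rceil$, and $d=h\nu$. Let $q$ be a prime with $2d<q\le4d$. Fix distinct vectors $\vec z_1,\dots,\vec z_m\in\{1\}\times\{0,\dots,h-1\}^\nu$. For each $w\in\{0,1\}^m$, there is a homogeneous polynomial $Q_w$ of degree $d$ over $\F_q$ with $Q_w(\vec z_j)=w_j$ for all $j$. To obtain it, interpolate in the last $\nu$ variables and homogenize with the first. For every vector $\vec y$,
\begin{equation}\label{eq:leading}
\text{the coefficient of $s^d$ in $Q_w(\vec y+s\vec z_j)$ is $w_j$.}
\end{equation}

Let $B=2(\nu+1)qh$ and $N=B^{\nu+1}$. For $y\in\Z_N$, write $\vec y$ for its vector of base-$B$ digits. Let $z_j$ be the number with digits $\vec z_j$. Call $y$ \emph{safe} if all its digits are below $B-qh$. At least half of all $y$ are safe. For safe $y$ and $0\le t<q$, the number $y+tz_j$ has digits $\vec y+t\vec z_j$, as no carries occur.

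\textbf{A verifier with small circuits.} Append a coordinate $t\in\Z_q$ and then a coordinate $y\in\Z_N$ to the random string $x$. Replace each table $T$ by a table $\hat T$ that is also indexed by $y$. Its intended content is $\hat T(a,y)=Q_{T(a)}(\vec y)$.

Consider an old query that, on $x$, uses bit $j$ of $T(a)$. For this query, we add a table $L$ indexed by $x$ and $y$, but not by $t$. Each of its symbols represents a univariate polynomial of degree at most $d$. The intended one is $s\mapsto Q_{T(a)}(\vec y+s\vec z_j)$. The new verifier reads $L(x,y)$ and $\hat T(a,y+tz_j)$. This is a legal query, because the shift $tz_j$ depends only on earlier coordinates.

If $y$ is unsafe, the verifier accepts. Otherwise it checks, for each old query, that $L(x,y)$ takes the value $\hat T(a,y+tz_j)$ at $t$. It also checks that the coefficients of $s^d$ in these polynomials are bits that the old verifier accepts on $x$. Completeness follows from \eqref{eq:leading}.

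For soundness, fix any proof and any safe $y$. We extract a proof for the old verifier. For each $T$, $a$, and $j$, consider the function $t\mapsto\hat T(a,y+tz_j)$. Since $q>2d$, at most one polynomial of degree at most $d$ agrees with it on at least $3q/4$ points. Let bit $j$ of $T(a)$ be the coefficient of $s^d$ in that polynomial, if the polynomial exists and the coefficient is a bit. Otherwise let it be $0$.

Suppose the old verifier rejects this proof on $x$. Then either the check on the coefficients fails, or some $L(x,y)$ has a coefficient different from the extracted bit. In the latter case, $L(x,y)$ disagrees with the corresponding function on more than a quarter of the values $t$. Hence the gap drops by a factor of at most $8$. The new symbols and circuits have size $(\log m)^{O(1)}$, and $|\Omega|$ grows by the factor $qN=m^{O(1)}$.

\textbf{Restoring narrowness.} Pad the symbols to equal length. Encode each with an explicit binary linear code of constant rate and constant relative distance $\rho_0$. Replace each circuit by one that checks that its $g=O(1)$ input blocks are codewords whose messages satisfy the former circuit. Apply Theorem~\ref{thm:pcpp} with $\rho=\rho_0/(2g)$.

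We store the auxiliary strings in a new table indexed by all existing coordinates. We then append one more coordinate for the random bits of the test. The resulting verifier uses $O(1)$ bits, has symbols of length $(\log m)^{O(1)}$, and is complete.

Given any proof, decode each encoded symbol to a nearest codeword. Suppose the former circuit rejects the decoded symbols. Then every accepted input has some block that differs from the decoded codeword, and this block is at relative distance at least $\rho_0/2$ from the block read. So the test rejects with probability at least $1/2$, and the gap remains constant.
\end{proof}

\begin{lemma}\label{lem:onebit}
There is a good verifier with one-bit symbols.
\end{lemma}
\begin{proof}
Let $n$ be the size of the 3SAT formula. Two applications of Lemma~\ref{lem:shrink} give a good narrow verifier with $m=(\log\log n)^{O(1)}=O(\log n)$.

Append a coordinate $y\in\Z_{2^m}$. Replace each table $T$ by a table $\hat T$ that is also indexed by $y$. The intended value of $\hat T(a,y)$ is the inner product modulo $2$ of $T(a)$ with the binary digits of $y$. To obtain bit $j\in\{0,\dots,m-1\}$ of $T(a)$, read $\hat T(a,\cdot)$ at $y$, $y+2^j$, and $y-2^j$. One of the last two addresses is the number $y^{(j)}$ obtained by flipping digit $j$ of $y$. The verifier uses $\hat T(a,y)\oplus\hat T(a,y^{(j)})$ as the bit.

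The intended tables return the correct bits. For arbitrary tables and each fixed $y$, the returned bits form one fixed proof for the old verifier, so the gap is preserved. Finally, $|\Omega|$ grows by the factor $2^m=n^{O(1)}$.
\end{proof}

\subsection{Monotone formulas}\label{sec:formula}
We use the monotone expanders of Bourgain and Yehudayoff.

\begin{theorem}[\cite{BY}]\label{thm:by}
There are constants $d_0$ and $c>0$ such that, for every $N$, one can construct in time $N^{O(1)}$ strictly increasing partial maps $\psi_1,\dots,\psi_{d_0}$ from $\{0,\dots,N-1\}$ to itself with $|\bigcup_j\psi_j(A)|\ge(1+c)|A|$ whenever $|A|\le N/2$.
\end{theorem}
For bounded $N$, one may simply take all translations. As in \cite{PY}, the expanders will force copies of a variable to agree.

\begin{proof}[Proof of Lemma~\ref{lem:monotone}]
Take the verifier of Lemma~\ref{lem:onebit}, and let $g$ be its number of queries. Order $\Omega$ lexicographically, with $x_1$ most significant. Create a variable $(T,x)$ for every table $T$ and every $x\in\Omega$, ordered first by $T$ and then by $x$. This variable is intended to equal the entry of $T$ at $(x_i)_{i\in S(T)}$. There are two kinds of clauses.

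\textbf{Consistency clauses.} Fix a table $T$, a coordinate $i\notin S(T)$, and a map $\psi_j$ from Theorem~\ref{thm:by} for $N_i$. For each $x$ with $\psi_j(x_i)$ defined, let $x'$ be $x$ with $x_i$ replaced by $\psi_j(x_i)$. Add the two clauses expressing $(T,x)=(T,x')$. The map $x\mapsto x'$ is strictly increasing, so these clauses form two sequences of the required kind.

\textbf{Test clauses.} For each query, set $\sigma_i=0$ outside the index set of its table $T$, and define $\pi(x)=(x_i+\sigma_i(x_1,\dots,x_{i-1}))_{i\in[r]}$. The map $\pi$ is a bijection of $\Omega$, since it can be inverted one coordinate at a time. On the string $x$, let the query read the variable $(T,\pi(x))$. Express acceptance on $x$ by at most $2^g$ clauses, one for each rejected tuple of answers.

Represent all shifts by integers in $\{0,\dots,N_i-1\}$. Partition $\Omega$ into at most $2^{gr}$ parts, according to which of the additions $x_i+\sigma_i$ wrap around. Each map $\pi$ is strictly increasing on each part. Indeed, suppose $x<x'$ lie in one part and first differ in coordinate $i$. Then $\pi(x)$ and $\pi(x')$ agree before coordinate $i$. In that coordinate they have the same shift and the same wrap-around, so $\pi(x)_i<\pi(x')_i$. Thus the test clauses form $O(1)$ sequences as well.

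We split each sequence further, according to which positions of a clause hold the same variable. Deleting tautologies and repeated literals then leaves an $O(1)$-monotone formula with $O(|\Omega|)$ clauses. If some proof is always accepted, this formula is satisfiable.

Conversely, suppose an assignment violates $V$ clauses, and view the variables of a table $T$ as a function $f\colon\Omega\to\{0,1\}$. Fix a coordinate $i\notin S(T)$ and the values of all other coordinates. On the resulting line, let $A$ be the smaller of the two level sets of $f$. By Theorem~\ref{thm:by}, at least $c|A|$ consistency clauses on this line are violated. Two independent random points of the line have different values with probability at most $2|A|/N_i$.

Now take a random $x\in\Omega$ and resample its coordinates outside $S(T)$, one at a time. By a union bound, $f$ changes with probability at most $2V/(c|\Omega|)$. Fixing the best outcome of the resampling gives a content for $T$ that disagrees with at most $2V/c$ of the variables $(T,x)$. We do this for every table. Since each $\pi$ is a bijection, the resulting proof is rejected on at most $V+2gV/c$ strings. For an unsatisfiable 3SAT formula, $V$ is therefore at least a constant times $|\Omega|$.
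\end{proof}

\subsection{From monotone formulas to arcs}\label{sec:arcs}
Take a formula from Lemma~\ref{lem:monotone} with $M$ clauses. After deleting unused variables, it has $n\le DM$ variables. Each variable occurs in at most $D^2$ clauses. So we can greedily give each variable one of $O(1)$ \emph{types}, such that the variables of any clause have distinct types.

We split the sequences so that, within a sequence, the type at each position is fixed. Let $D'=O(1)$ be the new number of sequences. Each variable now occurs in at most one clause of each sequence.

We first build a directed multigraph $G$. Its gadgets are triangulated tori, following the NP-hardness proofs of Holyer \cite{Holyer} and Colbourn \cite{Colbourn} for triangle decomposition.

\paragraph{Variables.}
Let $b=3D'+3$. The gadget of a variable has vertex set $\Z_b^2$, with edges from each vertex $u$ to $u+(1,0)$, $u+(0,1)$, and $u-(1,1)$. The vertex $(u_1,u_2)$ belongs to \emph{part} $u_1+u_2\bmod3$, so each edge leads from some part $i$ to part $i+1$ (mod $3$). The directed triangles are exactly the \emph{up faces} $\{u,u+(1,0),u+(1,1)\}$ and the \emph{down faces} $\{u,u+(0,1),u+(1,1)\}$. Each edge lies in one face of each kind.

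If the variable occurs in sequence $f\in[D']$, we mark a face at $u=(3f,0)$ as the \emph{port} of that occurrence. It is the up face for a positive literal and the down face for a negative one. Different ports of a gadget share no vertex and are joined by no edge.

\paragraph{Clauses.}
For a clause with $w$ literals, identify its $w$ ports, merging vertices of the same part. This creates three groups of $w$ parallel edges, and we delete one edge from each group. The three vertices of the merged port are called \emph{shared}. All vertices outside ports are \emph{private}.

The resulting multigraph $G$ has $3k$ edges, where $k=b^2n-M\le b^2DM$. At every vertex, the in-degree equals the out-degree.

\paragraph{The ring.}
We partition the vertices of $G$ into $\theta=O(1)$ ordered \emph{tracks}.
\begin{itemize}
\item For each type and each $u\in\Z_b^2$, the private copies of $u$ in the gadgets of that type form a track, ordered by variable.
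\item For each sequence and each part, the shared vertices of that sequence in that part form a track, ordered as the clauses are.
\end{itemize}
The nodes of the ring are the vertices of $G$. Going clockwise, we list part $0$, then part $1$, then part $2$, and within a part we list one track after another. An edge $(u,v)$ becomes the request whose arc runs clockwise from $u$ to $v$. For RRC, the complementary arc is allowed too.

\begin{lemma}\label{lem:complete}
If the formula is satisfiable, then $\opt\le k$.
\end{lemma}
\begin{proof}
Take all up faces of the true variables and all down faces of the false variables. These triangles partition the edges present before the deletions. Every clause has a true literal, whose port is among the chosen faces. Omit one such port per clause. As parallel edges are interchangeable, the remaining $k$ triangles partition the edges of $G$. The three arcs of a directed triangle are disjoint, so each triangle can be a color class.
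\end{proof}

\begin{lemma}\label{lem:sound}
For any $\eta>0$, if $\opt\le(1+\eta)k$, then some assignment violates at most $O(\eta M)$ clauses.
\end{lemma}
\begin{proof}
Three links of the ring join different parts. The clockwise arc of each request contains one of them, and its complement contains the other two. Hence a color class has at most three requests. Call it \emph{full} if it has three. A full class uses the clockwise arcs of edges $e_0,e_1,e_2$, where $e_i$ starts in part $i$. Since these arcs are disjoint,
\begin{equation}\label{eq:order}
\operatorname{head}(e_i)\le\operatorname{tail}(e_{i+1})\quad\text{in the order of part $i+1$, for all }i\in\Z_3.
\end{equation}
An optimal coloring has at least $3k-2(1+\eta)k$ full classes. Thus at most $6\eta k$ edges lie outside full classes.

Call a full class \emph{aligned} if $\operatorname{head}(e_i)$ and $\operatorname{tail}(e_{i+1})$ lie in the same track for each $i$.

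\begin{claim}
At most $6\eta\theta k$ full classes are not aligned.
\end{claim}
\begin{proof}
Number the tracks $1,\dots,\theta$ in the order in which they were listed. Let the \emph{slope} of an edge be the track number of its head minus that of its tail. The slopes sum to zero, as in-degrees equal out-degrees. By \eqref{eq:order}, a full class has total slope at most $0$, and at most $-1$ if it is not aligned. The other edges have total slope at most $6\eta\theta k$.
\end{proof}

\begin{claim}
Every aligned class is a directed triangle of $G$.
\end{claim}
\begin{proof}
The class visits three tracks. We find a labeling of their vertices that strictly increases along each track and agrees on the two ends of each $e_i$. By \eqref{eq:order}, the labels then cannot decrease as we go around the class. So they are all equal, and \eqref{eq:order} holds with equality.

An edge between two shared vertices stays within one clause. So if all three tracks are shared, we label each vertex by its clause.

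Otherwise some track is private, say of type $X$. Each other track is joined to it by an edge. That track is therefore either private of type $X$, or shared and from a sequence with a position of type $X$. Label a private vertex by its variable, and a shared vertex by the unique variable of type $X$ in its clause. These labels agree on the two ends of each $e_i$. They strictly increase along private tracks by construction, and along shared tracks because the formula is monotone.
\end{proof}

By the two claims, all but $6\eta(1+3\theta)k$ edges lie in classes that are triangles. Call a variable \emph{intact} if all its edges outside ports lie in such classes. At most $6\eta(1+3\theta)k$ variables are not intact.

Consider an intact variable. Each of its edges outside ports has a private end. A triangle through such an edge therefore has all its vertices in this gadget, and is a non-port face of it. Consequently, whenever two non-port faces share an edge, exactly one of them is a color class. The non-port faces are connected under this adjacency, because a path through a port can be rerouted around a vertex of that port. So the non-port faces that are color classes are either exactly the up faces or exactly the down faces. Set the variable to true in the first case and to false in the second. Variables that are not intact get arbitrary values.

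Suppose a clause has $w$ literals, all false and all on intact variables. Fix one side of its merged port. In each of the $w$ gadgets, the face across this side has the opposite kind to the port, so it is a color class. These $w$ distinct classes need $w$ parallel edges, but only $w-1$ exist. This is a contradiction.

Hence every violated clause contains a variable that is not intact. The number of such clauses is at most $6\eta(1+3\theta)kD'=O(\eta M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The construction takes polynomial time. Choose $\eps_0$ so small that, for $\eta=\eps_0$, the bound of Lemma~\ref{lem:sound} is less than $\gamma M$. The theorem then follows from Lemmas~\ref{lem:monotone}, \ref{lem:complete}, and~\ref{lem:sound}.
\end{proof}

\end{document}
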